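# Kinetic flame and detonation profiles for the Boltzmann equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** *The jump conditions across a combustion front do not determine how fast it moves. We construct travelling combustion waves for the Boltzmann equation of a hard-sphere gas with a slow exothermic reaction $A+B\to2B$. The heat release, and hence the amplitude, is arbitrary. If $k\ll1$ is the size of the reactive cross-section, nonnegative profiles exist at all speeds from $(c_*+o(1))\sqrt k$ to just below the Chapman–Jouguet deflagration speed, and at speeds above the Chapman–Jouguet detonation speed. Under a fixed Gaussian bound, there are none below $(c_*-o(1))\sqrt k$. The constant $c_*$ is the minimal speed of the classical flame equations. The earlier existence theorems known to us for such kinetic fronts concern inert shocks or scalar models.*

**Contents.** 1. Introduction. 2. Outline. 3. Estimates for the collision operators. 4. Linear estimates. 5. Linear existence. 6. Fixed point argument. 7. Proof of the main theorem. A. Chapman–Enskog computations. B. Construction and analysis of the fluid flames.

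## 1. Introduction

The oldest theory of combustion waves treats them as discontinuities in an inviscid gas. Let a monatomic gas with density, velocity and temperature $(\rho,u,T)=(1,s,1)$ flow into a stationary front, and let each molecule release the energy $q>0$ when it burns. Once a fraction $Z$ has burnt, the conservation laws give
$$\rho u=s,\qquad \rho(u^2+T)=1+s^2,\qquad u^2+5T=s^2+5+2qZ. \tag{1.1}$$
This is a quadratic equation for $u$. The root issuing from the fresh state is
$$8u=5(s+s^{-1})+(3s-5s^{-1})\big(1-32qZ\,(3s-5s^{-1})^{-2}\big)^{1/2}. \tag{1.2}$$
There is no real root at $Z=1$ when $s$ lies strictly between the Chapman–Jouguet speeds
$$s_\pm=\tfrac13\big(\sqrt{8q+15}\pm\sqrt{8q}\big).$$
For $s\notin[s_-,s_+]$, formula (1.2) defines a smooth curve of states, $0\le Z\le1$, on which $u,T>0$ and $u^2\ne5T/3$. Waves with $s<s_-$ are deflagrations, and waves with $s>s_+$ are detonations.

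These relations allow arbitrarily slow flames. To select a speed one must resolve the front. For an autocatalytic reaction at low Mach number, the classical model is
$$\kappa_0\sqrt T\,T'=c\big(\tfrac52(T-1)-qZ\big),\qquad d_0\sqrt T\,Y'=c(Y-Z),\qquad cZ'=T^{-2}r(T)\,Y(1-Y). \tag{1.3}$$
Here $Y$ is the fraction of product, $Z$ is its share of the mass flux, $r$ is the reaction rate, and $\kappa_0,d_0$ are the coefficients of heat conduction and diffusion. A *fluid flame* is a bounded solution on $\mathbb R$, with $\inf T>0$, along which $Z$ is nondecreasing from $0$ to $1$. Its final temperature is $T_b=1+2q/5$.

Equations of this type come from kinetic theory by a formal expansion [HC]. Whether the Boltzmann equation itself has combustion waves, and which speeds it selects, has to our knowledge been studied only formally and by particle simulation, as in [LN, AL]. We answer these questions for slow reactions.

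The fuel $A$ and the product $B$ are mechanically identical hard spheres with densities $F_A,F_B$, and $F=F_A+F_B$. In the frame of the wave,
$$\begin{aligned}
v_1\partial_xF_A&=Q(F_A,F)-kF_A\,\nu_b[F_B],\\
v_1\partial_xF_B&=Q(F_B,F)-kF_B\,\nu_b[F_A]+2kR^+(F_A,F_B),
\end{aligned}\qquad (x,v)\in\mathbb R\times\mathbb R^3. \tag{1.4}$$
The elastic operator is $Q(f,g)=Q^+(f,g)-f\nu[g]$, where
$$Q^+(f,g)=\iint|(v-v_*)\cdot\omega|\,f(v')g(v_*')\,d\omega\,dv_*,\qquad \nu[g]=2\pi\int|v-v_*|\,g(v_*)\,dv_*,$$
with $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$.

The reactive kernel $b$ is measurable, satisfies $0\le b(t)\lesssim1+t$, and is not almost everywhere zero. We set $\nu_b[g]=\int b(|v-v_*|)g(v_*)\,dv_*$ and define $R^+$ by
$$\int R^+(f,g)\varphi\,dv=\iiint b(|v-v_*|)f(v)g(v_*)\,\varphi\Big(\frac{v+v_*}2+\frac\sigma2\sqrt{|v-v_*|^2+4q}\Big)\frac{d\sigma}{4\pi}\,dv_*\,dv .$$
Thus a reactive collision conserves momentum and adds $q$ to the kinetic energy. No ignition temperature is needed, since pure fuel does not react.

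Let $\mu(\rho,u,T)$ be the Maxwellian with mean velocity $ue_1$. Write $\mu_T^0=\mu(1/T,0,T)$, and let $\mu_{s,Z}$ be the Maxwellian given by (1.1)–(1.2). The constants $\kappa_0,d_0$ are defined in (2.5), and $r(T)=\int\mu(1,0,T)\,\nu_b[\mu(1,0,T)]\,dv$. Set
$$w(\theta)=T^{-3/2}r(T),\qquad T=1+2q\theta/5 .$$
We assume that $w$ is monotone on $[0,1]$. Then (1.3) has a threshold $c_*>0$: there is no fluid flame for $c<c_*$, and there is exactly one, $(T_c,Y_c,Z_c)$, up to translation for $c>c_*$ (Appendix B).

All functions of $v$ are taken invariant under rotations about the $v_1$-axis. Let $E_a$ and $E_a^1$ be the spaces with norms
$$|f|_a=\operatorname{ess\,sup}_ve^{a|v|^2}|f|,\qquad |f|_{a,1}=|\langle v\rangle^{-1}f|_a .$$
A *profile with speed $s>0$* is a solution $F_A,F_B\ge0$ of (1.4), bounded in some $E_a$, such that in $L^1_v$
$$(F_A,F_B)\to(\mu(1,s,1),0)\ \text{ as }x\to-\infty,\qquad (F_A,F_B)\to(0,\mu_+)\ \text{ as }x\to+\infty,$$
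where $\mu_+$ is a Maxwellian.

**Theorem 1.1.** *Let $q>0$ be arbitrary and $0<\delta<1$. There are $k_0,a,C_0>0$ such that the following holds for $0<k\le k_0$.*

*(i) For every*
$$s\in\big[(c_*+\delta)\sqrt k,\ s_--\delta\big]\cup\big[s_++\delta,\ 1/\delta\big]$$
*there is a profile with speed $s$. It satisfies $F\le C_0e^{-a|v|^2}$ and $\mu_+=\mu_{s,1}$.*

*(ii) If $s=c\sqrt k$ with $c\ge c_*+\delta$ fixed, then after a translation*
$$\sup_x\Big|(F_A,F_B)(x)-\big((1-Y_c)\mu^0_{T_c},\,Y_c\,\mu^0_{T_c}\big)(\sqrt k\,x)\Big|_a\to0\qquad\text{as }k\to0 .$$
*If instead $s$ is fixed, then $(F_A,F_B)=((1-Z)\mu_{s,Z},Z\mu_{s,Z})+O(k)$ in $E_a$, uniformly in $x$, where $sZ'=kZ(1-Z)(\rho^2r(T)+O(k))$.*

*(iii) Let $C_1,a_1>0$ and $k\ll_{\delta,C_1,a_1}1$. Among profiles with $F\le C_1e^{-a_1|v|^2}$, there is none with $s\le(c_*-\delta)\sqrt k$, and there is at most one up to translation for each $s\le\sqrt k/\delta$.*

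*For any $k>0$, there is no profile with $s_-<s<s_+$.*

**Remark 1.2.** The line-of-centres kernel $b(t)=t(1-4E/t^2)_+$ gives the Arrhenius law $w=4\pi^{-1/2}T^{-1}e^{-E/T}$. This is monotone if the activation energy satisfies $E\le1$ or $E\ge T_b$. In the first case $c_*=2\sqrt{d_0w(0)}$. In the second,
$$c_*^2\ge2d_0\int_0^1w(y)\,y(1-y)\,dy,$$
so for large $E$ the minimal speed is set by the hot part of the flame and exceeds the value predicted by linearization.

**Remark 1.3.** The detonations above are of the weak type: they contain no shock. We do not construct strong detonations, we do not treat the three threshold speeds, and we say nothing about dynamical stability.

### Comparison with existing mathematical literature

The fluid theory goes back to Zel'dovich and Frank-Kamenetskii; see [ZBLM]. Rigorous results include [BNS, Ma] for flames, [BN] for isothermal autocatalysis, and [GS] for deflagrations and detonations of the reactive Navier–Stokes equations. Appendix B is a phase-plane comparison in this tradition.

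For inert gases, Caflisch and Nicolaenko [CN] constructed weak Boltzmann shock profiles. Later constructions are due to Métivier and Zumbrun [MZ], to Albritton, Bedrossian and Novack [ABN] for the Landau equation, to Wynter [W] without angular cutoff, and to Duan, Li and Zhang [DLZ] for binary mixtures. Liu and Yu [LY] and Pogan and Zumbrun [PZ] built centre manifolds for the steady equation. All these profiles lie near one Maxwellian.

The closest results with a reaction are those of Cuesta, Hittmeir and Schmeiser [CHS] and of Bouin, Calvez and Nadin [BCN]. They treat scalar kinetic models of Fisher–KPP type, with relaxation to a given equilibrium and with no momentum or energy balance. The second paper shows that fronts in such models accelerate when velocities are unbounded. So the existence of waves for (1.4) is not a formality, and we use repeatedly that the hard-sphere collision frequency controls $|v_1|$.

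Our strategy is taken from [ABN], which builds on [MZ]. Its key step is to apply the Chapman–Enskog expansion to the equation for the correction. This exposes a fluid system, into which the separately estimated microscopic part feeds back only at higher order. As in [ABN], we solve the linear problem with a modified collision operator and then remove the modification.

Several other ingredients are borrowed:

- Our modification is a damping term like that of Ukai, Yang and Yu [UYY].
- Testing against Chapman–Enskog functions appears in [BaCN] and [EGMW].
- The energy argument of Lemma 4.1 follows [BaCN].
- The freedom in the Gaussian weight was observed in [MZ].
- Lemma 3.1(c) is a simple form of Lions' compactness theorem [L].

## 2. Outline

Write $\|f\|=\operatorname{ess\,sup}_x|f(x)|_a$ and $\|f\|_*=\operatorname{ess\,sup}_x|f(x)|_{a,1}$, also for pairs of functions. Let $\mathbb Y_a=\{\|f\|_*<\infty\}$ and $\mathbb X_a=\{\|f\|+\|v_1\partial_xf\|_*<\infty\}$. If $f\in\mathbb X_a$, then $f(\cdot,v)$ is Lipschitz for almost every $v$, so $f(x)\in E_a$ is defined for every $x$.

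### 2.1. The Chapman–Enskog expansion

#### 2.1.1. Conservation laws

Set
$$\mathcal S=2R^+(F_A,F_B)-F_B\nu_b[F_A],\qquad\mathcal R=\mathcal S-F_A\nu_b[F_B],\qquad W=\int F_A\nu_b[F_B]\,dv .$$
Then (1.4) is equivalent to
$$v_1\partial_xF=Q(F,F)+k\mathcal R,\qquad v_1\partial_xF_B=Q(F_B,F)+k\mathcal S, \tag{2.1}$$
and
$$\int\mathcal S\,dv=W,\qquad\int\mathcal R\,(1,v_1,\tfrac12|v|^2)\,dv=(0,0,qW). \tag{2.2}$$
For a profile, define $Z$ by $sZ=\int v_1F_B\,dv$. It follows that
$$sZ'=kW\ge0,\qquad\int v_1(1,v_1,\tfrac12|v|^2)F\,dv=\big(s,\ 1+s^2,\ \tfrac s2(s^2+5)+qsZ\big). \tag{2.3}$$
Hence $Z$ is nondecreasing from $0$ to $1$, and $\mu_+$ solves (1.1) with $Z=1$. This proves the last assertion of Theorem 1.1.

#### 2.1.2. Linearized operators

For a Maxwellian $\mu$, let
$$\mathsf Lf=-Q(\mu,f)-Q(f,\mu),\qquad\mathsf Df=-Q(f,\mu).$$
We use the following classical facts ([CIP, Chapter 7] for $\mathsf L$, and [LMT] for $\mathsf D$). Both operators are symmetric and nonnegative in $L^2(\mu^{-1}dv)$, and both have a spectral gap. Under our symmetry, $\ker\mathsf L=\mu\operatorname{span}\{1,v_1,|v|^2\}$ and $\ker\mathsf D=\mathbb R\mu$. The compression of $v_1$ to $\ker\mathsf L$ has the eigenvalues $u$ and $u\pm\sqrt{5T/3}$.

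At $\mu=\mu^0_T$, define $\chi_1,\chi_2$ by
$$\mathsf L(\mu\chi_1)=\tfrac12v_1(|v|^2-5T)\mu,\qquad\mathsf D(\mu\chi_2)=v_1\mu, \tag{2.4}$$
with $\mu\chi_1\perp\ker\mathsf L$ and $\mu\chi_2\perp\ker\mathsf D$. Both are odd in $v_1$. By scaling (Appendix A), there are constants $\kappa_0,d_0>0$ with
$$\int v_1\chi_1\,\partial_T\mu^0_T\,dv=\kappa_0\sqrt T,\qquad\int v_1\chi_2\,\mu_T^0\,dv=d_0\sqrt T. \tag{2.5}$$

#### 2.1.3. The two regimes

We decompose
$$F=M+h,\qquad F_B=YF+g,\qquad F_A=(1-Y)F-g,\qquad\mathbf h=(h,g). \tag{2.6}$$
The Maxwellian $M$ depends on slow variables $\xi$, which range over a compact box $\mathcal B$. The operators $\mathsf L,\mathsf D$ are taken at a reference Maxwellian $\mu$. The small parameter is called $\varepsilon$.

*Slow regime.* Here $\varepsilon=s$ and $k=\beta s^2$ with $0<\beta\le\beta_0$. We take
$$\xi=(T,Y,Z)\in\mathcal B=[T_0,T_1]\times[-1,2]^2,\qquad0<T_0<1<T_b<T_1 .$$
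The Maxwellian $M$ has temperature $T$, satisfies the first two equations of (1.1), and has $u=O(s)$. The reference is $\mu=\mu^0_T=M+O(s)$.

*Fast regime.* Here $\varepsilon=k$, and $s$ lies in a compact subset of $(0,s_-)\cup(s_+,\infty)$. We take $\xi=Z\in\mathcal B=[0,1]$, $Y=Z$ and $M=\mu=\mu_{s,Z}$.

In both regimes $a$ is fixed so that $2aT<1$ on $\mathcal B$. We write $\xi_-,\xi_+$ for the points with $Y=Z=0$, $M=\mu_{s,0}$ and with $Y=Z=1$, $M=\mu_{s,1}$.

Since $Q(YF,F)=YQ(F,F)$, the system (2.1) becomes
$$v_1\partial_x\mathbf h+(\mathsf Lh,\mathsf Dg)=\mathcal Q-v_1(\partial_xM,\ Y'F), \tag{2.7}$$
where
$$\mathcal Q_1=Q(M-\mu,h)+Q(h,M-\mu)+Q(h,h)+k\mathcal R,\qquad\mathcal Q_2=Q(g,F-\mu)+k(\mathcal S-Y\mathcal R).$$

#### 2.1.4. Extracting the fluid equations

Consider the test functions
$$\varphi_1=(1,0),\quad\varphi_2=(v_1,0),\quad\varphi_3=(\tfrac12|v|^2,0),\quad\varphi_4=(0,1).$$
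In the slow regime we add $\varphi_5=(\chi_1,0)$ and $\varphi_6=(0,\chi_2)$. Put $\ell_i(\mathbf h)=\int v_1\varphi_i\cdot\mathbf h\,dv$. We impose
$$\ell(\mathbf h)=s\,\mathfrak j(\xi). \tag{2.8}$$
In the fast regime $\mathfrak j=0$. In the slow regime
$$\mathfrak j=(0,0,e,Z-Y,0,0),\qquad e=qZ-\tfrac52(T-1)+\tfrac12(s^2-u^2).$$
The first four conditions restate the definition of $Z$ and the flux identities in (2.3). The last two fix $T$ and $Y$.

Differentiate $\ell_5=\ell_6=0$ using (2.7). By (2.4) and (2.8), $\int\chi_1\mathsf Lh\,dv=se$ and $\int\chi_2\mathsf Dg\,dv=s(Z-Y)$. We obtain
$$\begin{aligned}
T'\int v_1(\chi_1\partial_TM-h\,\partial_T\chi_1)\,dv&=-se+\int\chi_1\mathcal Q_1\,dv,\\
Y'\int v_1\chi_2F\,dv&=s(Y-Z)+\int\chi_2\mathcal Q_2\,dv+T'\int v_1g\,\partial_T\chi_2\,dv,\\
sZ'&=kW .
\end{aligned} \tag{2.9}$$
This is the Chapman–Enskog expansion in dual form, with an exact remainder. By (2.5), its leading part is (1.3). For small $s$ and $\mathbf h$ we write (2.9) as $\xi'=X(\xi,\mathbf h)$. In the fast regime $X=kW/s$.

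### 2.2. Solving for the correction

The matrix $\Gamma_{ij}=\ell_i(\mu\varphi_j)$ is invertible. In the fast regime this holds because $u\ne0$ and $u^2\ne5T/3$.

In the slow regime, replace $\frac12|v|^2$ by $\frac12(|v|^2-5T)$. By parity and (2.4), the only nonzero entries then pair $1$ with $v_1$ and $|v|^2-5T$ with $\chi_1$ in the first component, and $1$ with $\chi_2$ in the second.

Let $\mathsf J\mathfrak c=\mu\sum_j(\Gamma^{-1}\mathfrak c)_j\varphi_j$, so that $\ell(\mathsf J\mathfrak c)=\mathfrak c$. For a path $\xi(x)\in\mathcal B$, define the damped operator
$$\mathcal A_\xi\mathbf h=v_1\partial_x\mathbf h+(\mathsf Lh,\mathsf Dg)+v_1\mathsf J\ell(\mathbf h).$$
It does not couple $h$ and $g$.

**Proposition 2.1 (Linear estimate).** *There are $\eta,C>0$ such that, for every path $\xi:\mathbb R\to\mathcal B$ with $\operatorname{Lip}\xi\le\eta$, the map $\mathcal A_\xi:\mathbb X_a\to\mathbb Y_a$ is bijective and*
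$$\|\mathbf h\|\le C\|\mathcal A_\xi\mathbf h\|_*,\qquad\|e^{-\eta|x|}\mathbf h\|\le C\|e^{-\eta|x|}\mathcal A_\xi\mathbf h\|_* .$$

Under (2.8), equation (2.7) can be written as
$$\xi'=X(\xi,\mathbf h),\qquad\mathcal A_\xi\mathbf h=\mathcal N(\xi,\mathbf h):=\mathcal Q-v_1(\partial_xM,Y'F)+s\,v_1\mathsf J\,\mathfrak j(\xi). \tag{2.10}$$
In $\mathcal N$, the derivatives of $\xi$ are replaced by the components of $X$. By Lemmas 3.1 and 3.3, $X$ and $\mathcal N$ are smooth on $\mathcal B$ times a small ball of $E_a^2$, with $\mathcal N$ taking values in $(E^1_a)^2$. From their formulas,
$$|(X,\mathcal N)|+|D_\xi(X,\mathcal N)|\lesssim\varepsilon+|\mathbf h|_a^2,\qquad|D_{\mathbf h}(X,\mathcal N)|\lesssim\varepsilon+|\mathbf h|_a. \tag{2.11}$$

**Proposition 2.2 (Reduction).** *Let $K\gg1$ and $\varepsilon\ll_K1$. There is $\Phi:\mathcal B\to E_a^2$ with $\sup|\Phi|_a+\operatorname{Lip}\Phi\lesssim\varepsilon$ and the following properties.*

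*(a) If $\xi:\mathbb R\to\mathcal B$ solves $\xi'=X(\xi,\Phi(\xi))$, then (2.6) with $\mathbf h=\Phi(\xi)$ is a solution of (1.4) in $\mathbb X_a$.*

*(b) If a solution of (1.4) has the form (2.6), with $\xi:\mathbb R\to\mathcal B$ Lipschitz, $\|\mathbf h\|\le K\varepsilon$ and (2.8), then $\mathbf h=\Phi(\xi)$.*

*(c) The second component of $\Phi$ vanishes where $Y=Z\in\{0,1\}$. Moreover $\Phi(\xi_\pm)=0$ and $X(\xi_\pm,0)=0$.*

**Remark 2.3 (Main difficulties).** The temperature changes by an arbitrary factor across the wave, so no single Maxwellian provides an $L^2$ framework. We therefore use energy estimates only with frozen coefficients, and pass to variable coefficients by compactness.

Also, slow fronts are ruled out by positivity, at an end where $F_B$ is exponentially small. An error that is merely uniformly small cannot detect this. Property (c) makes the error in $F_B$ small relative to $F_B$.

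## 3. Estimates for the collision operators

We write $f_n\rightharpoonup f$ if $f_n$ is bounded in $E_a$ and converges weakly-$*$.

**Lemma 3.1.** *(a) The expressions $Q^+(f,g)$, $R^+(f,g)$, $f\nu[g]$ and $f\nu_b[g]$ define bounded bilinear maps $E_a\times E_a\to E^1_a$.*

*(b) If $0<a<a'$, then $Q^+(e^{-a'|\cdot|^2},e^{-a|\cdot|^2})\lesssim\langle v\rangle^{-1}e^{-a|v|^2}$.*

*(c) $Q^+$ is symmetric. If $f_n\rightharpoonup f$ and $g_n\rightharpoonup g$, then $Q^+(f_n,g_n)\to Q^+(f,g)$ and $\nu[g_n]\to\nu[g]$ locally uniformly in $v$.*

*Proof.* (a) It suffices to take $f=g=e^{-a|v|^2}$. The loss terms are immediate, and for $Q^+$ we use conservation of energy. For $R^+$, pass to the outgoing velocities $v,v_*$. With $t=|v-v_*|$ and $t_0=(t^2-4q)^{1/2}$,
$$R^+(f,f)(v)=e^{2aq}e^{-a|v|^2}\int_{t^2>4q}b(t_0)\frac{t_0}t\,e^{-a|v_*|^2}dv_*\lesssim\langle v\rangle e^{-a|v|^2}.$$

(b) The product of the two Gaussians is $e^{-a|v|^2-a|v_*|^2-(a'-a)|v'|^2}$, and $|v'|\ge|v\times\omega|$. The claim follows from $\int_{\mathbb S^2}e^{-(a'-a)|v\times\omega|^2}d\omega\lesssim\langle v\rangle^{-2}$.

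(c) Write $v_*=v+t\omega+\zeta$ with $\zeta\perp\omega$, so that $v'=v+t\omega$ and $v_*'=v+\zeta$. With $f_v(\omega)=\int_{\mathbb R}|t|f(v+t\omega)\,dt$, we get
$$Q^+(f,g)(v)=\tfrac12\langle f_v,\mathcal Fg_v\rangle_{L^2(\mathbb S^2)},$$
where $\mathcal F$ integrates over the great circle orthogonal to $\omega$. This is the Funk transform. It acts on spherical harmonics of degree $n$ by the factor $2\pi P_n(0)$, which tends to zero, so it is symmetric and compact.

Let $v_n\to v$. The functions $(f_n)_{v_n}$ are uniformly bounded. For even continuous $\phi$,
$$\int f_v\phi\,d\omega=2\int f(\zeta)\,\phi\Big(\frac{\zeta-v}{|\zeta-v|}\Big)\frac{d\zeta}{|\zeta-v|},$$
so $(f_n)_{v_n}$ converges weakly to $f_v$ in $L^2(\mathbb S^2)$. The same holds for $g_n$. Hence $Q^+(f_n,g_n)(v_n)\to Q^+(f,g)(v)$. The claim for $\nu$ is clear. ∎

**Lemma 3.2 (Transport).** *(a) If $\sigma(x,v)\approx\langle v\rangle$, then $v_1\partial_x+\sigma:\mathbb X_a\to\mathbb Y_a$ is bijective. If $v_1\partial_xf+\sigma f=z$, then for almost every $v$*
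$$\operatorname{ess\,inf}_x\,z/\sigma\le f(\cdot,v)\le\operatorname{ess\,sup}_x\,z/\sigma .$$

*(b) Every bounded sequence in $\mathbb X_a$ has a subsequence and a limit $f\in\mathbb X_a$ such that $f_n(x_n)\rightharpoonup f(x)$ whenever $x_n\to x$.*

*Proof.* Duhamel's formula expresses $f$ as an average of $z/\sigma$ over the backward characteristic, which gives (a). For (b), the bound
$$|f_n(x,v)-f_n(y,v)|\lesssim e^{-a|v|^2}\min\big(1,\langle v\rangle|x-y|/|v_1|\big)$$
gives equicontinuity with values in $L^1_v$. Apply the Arzelà–Ascoli theorem in the weak-$*$ topology. ∎

**Lemma 3.3.** *Let $2aT<1$, and write $(\mathsf L,\mathsf D)=\nu[\mu]-\mathsf K$.*

*(a) We have $|\mathsf K\mathbf h|\lesssim\langle v\rangle^{-1}e^{-a|v|^2}|\mathbf h|_a$. If $\mathbf h_n\rightharpoonup\mathbf h$, then $\mathsf K\mathbf h_n\to\mathsf K\mathbf h$ in $E^1_a$.*

*(b) For every $\gamma>0$, the functions $\chi_i$ depend smoothly on $T$ in the norm $\sup e^{-\gamma|v|^2}|\cdot|$. For $h,g\in E_a$,*
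$$\int\chi_1\mathsf Lh\,dv=\tfrac12\int v_1(|v|^2-5T)h\,dv,\qquad\int\chi_2\mathsf Dg\,dv=\int v_1g\,dv .$$

*Proof.* We have $\mathsf K\mathbf h=(2Q^+(\mu,h)-\mu\nu[h],\ Q^+(\mu,g))$, and $\mu\lesssim e^{-a'|v|^2}$ for some $a'>a$. So (a) follows from Lemma 3.1(b) and (c).

For (b), take any $a'\in(1/(4T),1/(2T))$. By (a), $\mathsf L$ and $\mathsf D$ are Fredholm of index zero from $E_{a'}$ to $E^1_{a'}$. Their kernels are the classical ones, because $E_{a'}^1\subset L^2(\mu^{-1}dv)$. Each is therefore an isomorphism between the subspaces on which its conserved moments vanish.

These subspaces do not depend on $T$, and the operators are smooth in $T$. Hence $\mu\chi_i$ is locally a smooth function of $T$ with values in $E_{a'}$. Take $a'$ close to $1/(2T)$ to obtain the first claim. The identities hold for compactly supported $h,g$ by symmetry, and in general by dominated convergence. ∎

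It follows that $\widehat{\mathsf K}=\mathsf K-v_1\mathsf J\ell$ also satisfies (a). It depends smoothly on $\mu$ as an operator from $E_a^2$ to $(E_a^1)^2$.

## 4. Linear estimates

We begin with constant coefficients. The next lemma plays the part of the Kawashima estimate in [ABN].

**Lemma 4.1.** *Let $\mu$ be a fixed reference Maxwellian. If $\mathbf h\in\mathbb X_a$ satisfies $v_1\partial_x\mathbf h+(\mathsf Lh,\mathsf Dg)=0$ and $\ell(\mathbf h)=0$, then $\mathbf h=0$.*

*Proof.* We first improve the weight. Fix $a'$ with $\max(a,1/(4T))<a'<1/(2T)$. For $0<\gamma\le1$, let
$$m_\gamma=e^{-a'|v|^2}+\gamma e^{-a|v|^2},\qquad N_\gamma=\operatorname{ess\,sup}_{x,v}|\mathbf h|/m_\gamma<\infty .$$
By Lemmas 3.1(b) and 3.2(a), $|\mathbf h|\le C\langle v\rangle^{-2}N_\gamma m_\gamma$, with $C$ independent of $\gamma$. So the supremum is determined in a fixed ball of velocities, where $|\mathbf h|/m_\gamma\lesssim\|\mathbf h\|$. Letting $\gamma\to0$ gives $\mathbf h\in\mathbb X_{a'}$.

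The function $I(x)=\int v_1|\mathbf h|^2\mu^{-1}dv$ is now bounded. Let $P$ be the orthogonal projection onto $\ker\mathsf L\times\ker\mathsf D$. The spectral gap gives
$$-I'\gtrsim\|(1-P)\mathbf h\|^2_{L^2(\mu^{-1})}.$$
Since $\Gamma$ is invertible, $\ell$ is injective on the range of $P$. Thus $\ell(\mathbf h)=0$ implies $\|P\mathbf h\|_{L^2(\mu^{-1})}\lesssim\|(1-P)\mathbf h\|_{L^2(\mu^{-1})}$, and so
$$-I'\gtrsim\|\mathbf h\|^2_{L^2(\mu^{-1})}.$$
The right side is therefore integrable in $x$, and tends to zero along sequences $x_n\to\pm\infty$. By the bound in $E_{a'}$, also $I(x_n)\to0$. As $I$ is monotone, it vanishes identically, and then so does $\mathbf h$. ∎

*Proof of the estimates in Proposition 2.1.* Suppose that the first estimate fails for every $\eta$. Then there are paths with $\operatorname{Lip}\xi_n\to0$ and functions with $\|\mathbf h_n\|=1$ and $\|\mathcal A_{\xi_n}\mathbf h_n\|_*\to0$. In the fast regime we allow $s$ to vary with $n$ in its compact set.

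Since $\mathcal A=v_1\partial_x+\nu[\mu]-\widehat{\mathsf K}$, Lemma 3.2(a) gives $\|\widehat{\mathsf K}\mathbf h_n\|_*\gtrsim1$. After a translation we may assume $|\widehat{\mathsf K}\mathbf h_n(0)|_{a,1}\gtrsim1$.

Along a subsequence, the reference Maxwellians converge locally uniformly to a constant $\mu$, and $\mathbf h_n\to\mathbf h$ as in Lemma 3.2(b). By Lemma 3.3(a), $\mathbf h(0)\ne0$, and $\mathbf h$ solves the damped homogeneous equation with coefficients frozen at $\mu$.

Test this equation against $\varphi_1,\dots,\varphi_4$. We get $\ell_i(\mathbf h)'+\ell_i(\mathbf h)=0$, so these bounded functions vanish. In the slow regime, Lemma 3.3(b) then gives the same equation for $\ell_5$ and $\ell_6$. Hence $\ell(\mathbf h)=0$, and Lemma 4.1 gives $\mathbf h=0$. This is a contradiction.

For the second estimate, apply the first to $e^{-\eta|x|}\mathbf h$. The commutator is bounded by $\eta|v_1|e^{-\eta|x|}|\mathbf h|$, and is absorbed after decreasing $\eta$. ∎

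## 5. Linear existence

*Proof of surjectivity in Proposition 2.1.* Assume first that $\xi$ and the right-hand side are periodic, with the same period. On periodic functions, $v_1\partial_x+\nu[\mu]$ is an isomorphism from $\mathbb X_a$ to $\mathbb Y_a$. By Lemmas 3.2(b) and 3.3(a), $\widehat{\mathsf K}$ is compact between these spaces. So $\mathcal A_\xi$ is Fredholm of index zero. It is injective by Section 4, hence surjective.

In general, restrict $\xi$ and the right-hand side to $[-n,n]$ and extend them periodically by even reflection. This does not increase $\operatorname{Lip}\xi$. The periodic solutions are bounded in $\mathbb X_a$ uniformly in $n$, and Lemma 3.2(b) gives a limit that solves the original problem. ∎

## 6. Fixed point argument

*Proof of Proposition 2.2.* **1. The contraction.** Extend $X$, $\mathcal N$ and the coefficients of $\mathcal A$ to all $\xi$ by composing with the nearest-point projection onto $\mathcal B$. Given $\xi_0$, consider the pairs $(\xi,\mathbf h)$ with
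$$\xi(0)=\xi_0,\qquad\operatorname{Lip}\xi\le K\varepsilon,\qquad\|\mathbf h\|\le K\varepsilon .$$
They form a complete metric space with the distance
$$\mathrm{dist}=\sup_xe^{-\eta|x|}|\xi-\tilde\xi|+\|e^{-\eta|x|}(\mathbf h-\tilde{\mathbf h})\| .$$
Define
$$(\xi,\mathbf h)\longmapsto\Big(\xi_0+\int_0^xX(\xi,\mathbf h)\,dy,\ \ \mathcal A_\xi^{-1}\mathcal N(\xi,\mathbf h)\Big).$$
By (2.11) and Proposition 2.1, this map preserves the space when $K\gg1$ and $\varepsilon\ll_K1$.

Compare two images. Their first components differ by at most $C_K\eta^{-1}\varepsilon\,\mathrm{dist}$ in the weighted norm. Their second components $\mathbf k,\tilde{\mathbf k}$ satisfy
$$\mathcal A_\xi(\mathbf k-\tilde{\mathbf k})=\mathcal N(\xi,\mathbf h)-\mathcal N(\tilde\xi,\tilde{\mathbf h})-(\mathcal A_\xi-\mathcal A_{\tilde\xi})\tilde{\mathbf k}.$$
The last term is $O(K\varepsilon|\xi-\tilde\xi|)$ in $E^1_a$. By (2.11) and the weighted linear estimate, $\mathbf k$ and $\tilde{\mathbf k}$ differ by at most $C_K\varepsilon\,\mathrm{dist}$. Hence there is a unique fixed point.

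Set $\Phi(\xi_0)=\mathbf h(0)$. For fixed points with initial values $\xi_0$ and $\tilde\xi_0$, the same bounds give $\mathrm{dist}\lesssim|\xi_0-\tilde\xi_0|$, and then $|\Phi(\xi_0)-\Phi(\tilde\xi_0)|_a\lesssim\varepsilon|\xi_0-\tilde\xi_0|$.

By uniqueness and translation invariance, every solution of (2.10) on $\mathbb R$ with $\|\mathbf h\|\le K\varepsilon$ satisfies $\mathbf h(x)=\Phi(\xi(x))$. This proves (b). Since the equation $\xi'=X(\xi,\Phi(\xi))$ is Lipschitz, each of its solutions comes from a fixed point.

**2. Removing the damping.** Let $\xi$ stay in $\mathcal B$, and put $\mathfrak c=\ell(\mathbf h)-s\mathfrak j(\xi)$. Then (2.7) holds with the extra term $-v_1\mathsf J\mathfrak c$ on the right. Test it against the $\varphi_i$. Using (2.2) and $sZ'=kW$, we find
$$\mathfrak c_i'+\mathfrak c_i=0\quad(i=1,2,3),\qquad\mathfrak c_4'+\mathfrak c_4=-Y'\mathfrak c_1 .$$
In the slow regime, (2.9) and Lemma 3.3(b) also give
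$$\mathfrak c_5'+\mathfrak c_5=\tfrac52T\mathfrak c_1-\mathfrak c_3,\qquad\mathfrak c_6'+\mathfrak c_6=-\mathfrak c_4 .$$
The $\mathfrak c_i$ are bounded on $\mathbb R$, so they vanish one after another. This proves (a).

**3. Pure gases.** Suppose that $Y=Z\in\{0,1\}$ and $g=0$. Then $F_A$ or $F_B$ vanishes, so $\mathcal R$, $\mathcal S$ and $W$ vanish. Hence so do the $Y$ and $Z$ components of $X$ and the second component of $\mathcal N$. The contraction therefore preserves this closed set, and the fixed point lies in it. Finally, $(\xi_\pm,0)$ are constant solutions of (2.10). This proves (c). ∎

## 7. Proof of the main theorem

### 7.1. The reduced equations

Let $\Delta=\min(|Y|+|Z|,\ |1-Y|+|1-Z|)$. By Proposition 2.2(c) and the Lipschitz bound on $\Phi$,
$$|g|_a\lesssim\varepsilon\Delta. \tag{7.1}$$

**Fast regime.** By (7.1), the reduced equation on $[0,1]$ is
$$sZ'=kZ(1-Z)\big(\rho^2r(T)+O(k)\big).$$
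It has an increasing solution from $0$ to $1$. As $\Phi(\xi_\pm)=0$, the corresponding solution of (1.4) has the required limits. It also has the form stated in (ii).

**Slow regime.** Put $T=1+2q\theta/5$ and $\lambda_0=2\kappa_0/5$, and use the variable $\tau$ with $d\tau=s\,dx/\sqrt T$. Inserting $\mathbf h=\Phi(\xi)$ in (2.9) gives
$$\lambda_0\dot\theta=\theta-Z+\mathcal E_1,\qquad d_0\dot Y=Y-Z+\mathcal E_2,\qquad\dot Z=\beta\big(w(\theta)Y(1-Y)+\mathcal E_3\big). \tag{7.2}$$
The functions $\mathcal E_i(\xi)$ and their Lipschitz constants are $O(s)$, uniformly in $\beta\le\beta_0$. Since $\mathcal E_2$ and $\mathcal E_3$ vanish where $Y=Z\in\{0,1\}$, they are $O(s\Delta)$. Without the $\mathcal E_i$, system (7.2) is (1.3) with $\beta=c^{-2}$.

Take $\beta_0=(c_*+\delta)^{-2}$. We show that there is $s_0>0$ such that (7.2) has a suitable orbit from $\xi_-$ to $\xi_+$ for all $s\le s_0$ and all $\beta\in(0,\beta_0]$.

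*Step 1: a trapping region.* For a small fixed $\gamma>0$, let
$$\Omega=\big\{\xi\in\mathcal B:\ 0<Z<1,\ \ Y\ge Z/2,\ \ \gamma(1-Z)\le1-Y\le2(1-Z)\big\}.$$
In $\Omega$ we have $0<Y<1$ and $\Delta\lesssim Y(1-Y)$. Therefore
$$\dot Z=\beta wY(1-Y)(1+O(s))>0 .$$
For small $s$, the field points strictly outward on the faces $T=T_0$ and $T=T_1$. It also does so on the three slanted faces:

- On $Y=Z/2$, the derivative of $Y-Z/2$ is at most $(-\frac1{2d_0}+Cs)Z<0$.
- On $1-Y=2(1-Z)$, the derivative of $(1-Y)-2(1-Z)$ is at least $(\frac1{d_0}-Cs)(1-Z)>0$.
- On $1-Y=\gamma(1-Z)$, the derivative of $(1-Y)-\gamma(1-Z)$ is at most $(-\frac{1-\gamma}{d_0}+C\gamma^2+Cs)(1-Z)<0$.

So a backward orbit can leave $\Omega$ only through $Z=0$.

*Step 2: the burnt end.* In $\Omega\cap\{Z\ge1/2\}$ we have $\dot Z\approx\beta(1-Z)$. Follow the orbit through $(\theta,Y,Z)=(1,1-1/n,1-1/n)$ backward until $Z=1/2$, and call that time $0$. The elapsed time tends to infinity with $n$. A subsequential limit is an orbit with $Z(0)=1/2$ which stays in $\Omega$ for $\tau\ge0$. Along it, $Y,Z\to1$.

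*Step 3: the fresh end.* On $\Omega\cap\{Y=2Z\}$,
$$\frac d{d\tau}(Y-2Z)\ge\Big(\frac1{d_0}-4\beta w(\theta)-Cs\Big)Z. \tag{7.3}$$
While the bracket is positive, the condition $Y\le2Z$ is preserved backward. In that case $\dot Z\approx\beta Z$ for $Z\le1/2$. The orbit then stays in $\Omega$ for all time, and $Y,Z\to0$ as $\tau\to-\infty$.

Since $Y(0)<1=2Z(0)$, this settles all $\beta\le\beta_1:=(8d_0\max_{\mathcal B}w)^{-1}$ for small $s$.

Suppose that the conclusion fails along $s_n\to0$ and $\beta_n\to\beta\in[\beta_1,\beta_0]$. A subsequence of the orbits from Step 2 converges to a forward orbit of the fluid system which tends to $(1,1,1)$ with $Z<1$. By Proposition B.1, it is the fluid flame, and $4d_0\beta w(0)<1$.

Choose $\theta_1>0$ so small that $[-\theta_1,\theta_1]$ lies in the range of $\theta$ allowed by $\mathcal B$, and $4d_0\beta w<1$ on this interval. By Proposition B.1 again, at some time $\tau_1<0$ the fluid flame satisfies
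$$|\theta|<\theta_1,\qquad0<Z<\theta_1/2,\qquad Y<2Z .$$
By continuous dependence, so does the $n$-th orbit for large $n$, and it lies in $\Omega$ on $[\tau_1,\infty)$. The first two upper bounds persist backward, by the equations for $\theta$ and $Z$. Hence (7.3) applies for all $\tau\le\tau_1$, which is a contradiction.

*Step 4: the limits.* Since $\xi_\pm$ are equilibria of (7.2),
$$\lambda_0\frac d{d\tau}(\theta-\theta_\pm)=(1+O(s))(\theta-\theta_\pm)+O(|Y-Y_\pm|+|Z-Z_\pm|).$$
As $\theta$ is bounded, $\theta\to\theta_\pm$ when $\tau\to\pm\infty$. Proposition 2.2 now gives a solution of (1.4) with the required end states.

For fixed $c$, the orbits converge locally uniformly to the fluid flame, as in Step 3. The convergence of $Z$ is uniform because $Z$ is monotone. The bounded solutions of the first two equations of (7.2) are
$$\theta(\tau)=\int_0^\infty e^{-t}Z(\tau+\lambda_0t)\,dt+O(s),\qquad Y(\tau)=\int_0^\infty e^{-t}Z(\tau+d_0t)\,dt+O(s), \tag{7.4}$$
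so they converge uniformly too. The changes of variable $\tau\mapsto\sqrt k\,x$ are uniformly bi-Lipschitz and converge locally uniformly. This gives (ii).

The slow regime covers $(c_*+\delta)\sqrt k\le s\le s_0$. The fast regime covers the remaining speeds in (i), once $k_0$ is small. Only the sign of the solution is left to check.

### 7.2. Positivity

In both regimes, the orbit satisfies $0<Y<1$ and
$$|g|_a+|Y'|\lesssim\varepsilon Y(1-Y).$$
Hence $f_A=F_A/(1-Y)$ and $f_B=F_B/Y$ satisfy $\|f_i-M\|\lesssim\varepsilon$. They solve
$$v_1\partial_xf_A+\sigma_Af_A=Q^+(f_A,F),\qquad v_1\partial_xf_B+\sigma_Bf_B=Q^+(f_B,F)+2kR^+(F_A,f_B),$$
where
$$\sigma_A=\nu[F]+k\nu_b[F_B]-\frac{v_1Y'}{1-Y},\qquad\sigma_B=\nu[F]+k\nu_b[F_A]+\frac{v_1Y'}Y .$$
Both coefficients are comparable to $\langle v\rangle$.

Let $n=\max_i\|f_i^-\|$, where $f^-$ denotes the negative part. Then $\|F^-\|\le n$ and $\|F_A^-\|\le n$. For some $a'>a$ we also have
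$$|F|+|f_i|\lesssim e^{-a'|v|^2}+\varepsilon e^{-a|v|^2}.$$
Now $Q^+(f,F)\ge-Q^+(f^-,|F|)-Q^+(|f|,F^-)$, and similarly for $R^+$. Lemmas 3.1 and 3.2(a) give
$$f_i\ge-C\big(\langle v\rangle^{-2}+\varepsilon\big)\,n\,e^{-a|v|^2}.$$
Fix $R$ with $C\langle R\rangle^{-2}\le1/4$. For small $\varepsilon$, we have $C\varepsilon\le1/4$, and $f_i>0$ on $|v|\le R$. Thus $n\le n/2$, so $n=0$. This completes the proof of (i) and (ii).

### 7.3. Nonexistence and uniqueness

Choose $a\le a_1/2$ so small that $T_1:=1/(3a)>T_b$. A Maxwellian $\mu^0_T\le C_1e^{-2a|v|^2}$ has $T\le1/(4a)$, and $T$ is bounded below in terms of $C_1$. Choose $T_0<1$ strictly below that bound. Constants may now depend on $C_1$ and $a$.

**Lemma 7.1.** *Let $0\le F\le C_1e^{-2a|v|^2}$ solve $v_1\partial_xF=Q(F,F)$ on $\mathbb R$, with $\int v_1F\,dv=0$ and $\int v_1^2F\,dv=1$. Then $F=\mu^0_T$ for a constant $T$.*

*Proof.* The upper bound and $\int v_1^2F\,dv=1$ imply $\nu[F]\gtrsim\langle v\rangle$. The entropy flux $H=\int v_1F\log F\,dv$ is bounded. It satisfies $H'=-\mathscr D(F)$, where
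$$\mathscr D(F)=\frac14\iiint|(v-v_*)\cdot\omega|\,(F'F_*'-FF_*)\log\frac{F'F'_*}{FF_*}\ge0$$
and primes on $F$ refer here to post-collisional velocities. To justify this, multiply the equation by $1+\log(F+\gamma)$ and let $\gamma\downarrow0$. The loss term converges by domination and the gain term by monotonicity. Note that $Q^+(F,F)=0$ almost everywhere on $\{F=0\}$.

Choose $x_n\to+\infty$ with $\mathscr D(F(x_n))\to0$ and $F(x_n)\rightharpoonup F_\infty$. By the Cauchy–Schwarz inequality, $\|Q(F,F)\|_{L^1_v}\lesssim\mathscr D(F)^{1/2}$. Since $F=(Q^+-Q)/\nu[F]$, Lemma 3.1(c) shows that $F(x_n)\to F_\infty$ in $L^1_v$ and that $Q(F_\infty,F_\infty)=0$.

By the H-theorem [CIP, Chapter 3], $F_\infty$ is a Maxwellian. It is at rest, so $H(x_n)\to0$. The same holds at $-\infty$. Hence $H\equiv0$ and $\mathscr D(F)=0$, so $F$ is a local Maxwellian. Then $Q(F,F)=0$, and $F$ is constant. ∎

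**Lemma 7.2.** *If $s$ and $k$ are small, every profile with $F\le C_1e^{-2a|v|^2}$ has the form (2.6), (2.8) of the slow regime, with $\|\mathbf h\|\lesssim s$ and $k\lesssim s^2$.*

*Proof.* **1. Closeness to local equilibrium.** Take profiles with $s_n,k_n\to0$, translated arbitrarily. They are bounded in $\mathbb X_{2a}$. By Lemmas 3.1 and 3.2(b), a subsequence of $(F_n,F_{B,n})$ converges to a solution $(F,G)$ of (2.1) with $k=0$. By (2.3) and Lemma 7.1, $F=\mu^0_{\bar T}$.

Next, $v_1\partial_xG+\mathsf DG=0$, and $\int v_1G\,dv=0$ because $0\le Z\le1$. By Lemma 3.3(b), $\int v_1\chi_2G\,dv$ is constant. Choose $\bar Y$ so that $\int v_1\chi_2(G-\bar YF)\,dv=0$. Lemma 4.1 gives $G=\bar YF$, and $0\le\bar Y\le1$.

The convergence at $x=0$ is strong in $E_a$. Indeed,
$$(v_1\partial_x+\nu[F_n])(F_n-F)=Q^+(F_n,F_n)-\nu[F_n]F+k_n\mathcal R_n .$$
The right side is bounded in $E^1_{2a}$. By Lemma 3.1(c), it tends to zero in $E_a^1$, locally uniformly in $x$. Multiply by a cutoff in $x$ of width $R$ and apply Lemma 3.2(a). This gives $\limsup|F_n(0)-F|_a\lesssim1/R$ for every $R$. The same argument applies to $F_{B,n}-G$.

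The translations were arbitrary. So, as $s,k\to0$, the pair $(F,F_B)(x)$ is uniformly close in $E_a$ to the set of pairs $(\mu^0_{\bar T},\bar Y\mu^0_{\bar T})$ above.

**2. The decomposition.** By (2.5) and the implicit function theorem, there is a unique $T(x)$ near the temperature of $F(x)$ with $\int v_1\chi_1(F-M)\,dv=0$. Set
$$Y=\int v_1\chi_2F_B\,dv\Big/\int v_1\chi_2F\,dv .$$
Then $\xi=(T,Y,Z)$ is Lipschitz with values in $\mathcal B$, condition (2.8) holds, and $\|\mathbf h\|=o(1)$. Thus (2.9) and (2.10) hold. Without any relation between $k$ and $s$, their formulas give
$$|T'|+|Y'|+|\mathcal N|_{a,1}\lesssim s+k+\|\mathbf h\|^2 .$$
The operator $\mathcal A_\xi$ depends only on $T$, which is therefore slowly varying. Proposition 2.1 yields $\|\mathbf h\|\lesssim s+k+\|\mathbf h\|^2$, and so $\|\mathbf h\|+|Y'|\lesssim s+k$.

**3. The bound on $k$.** The function $Y$ tends to $0$ and $1$ at the two ends. It thus lies in $[1/3,2/3]$ on an interval of length $\gtrsim(s+k)^{-1}$, and there $W\gtrsim1$. By (2.3),
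$$s=k\int W\,dx\gtrsim\frac k{s+k}.$$
For small $s$, this gives $k\lesssim s^2$. ∎

*Proof of Theorem 1.1(iii).* Let $s\le C\sqrt k$ and let $k$ be small. By Lemma 7.2, $\beta=k/s^2$ lies in a fixed compact subset of $(0,\infty)$. By Proposition 2.2(b), with $\beta_0$ and $K$ large enough, every profile in the given class comes from an orbit of (7.2) in $\mathcal B$. Normalize it by $Z(0)=1/2$.

Suppose there are such profiles with $k_n\to0$ and $s_n\le(c_*-\delta)\sqrt{k_n}$. A subsequence of the orbits converges to a solution of the fluid system in $\mathcal B$ with $\beta>c_*^{-2}$. Its component $Z$ is nondecreasing, takes values in $[0,1]$, and has $Z(0)=1/2$.

By (7.4), $\theta$ and $Y$ have the same limits at $\pm\infty$ as $Z$. The equation for $Z$ forces these limits to be $0$ and $1$. So the limit is a fluid flame, contrary to Proposition B.1.

For uniqueness, note that the orbit of a profile tends to $\xi_+$, as in Step 4 of Section 7.1. Let $J$ be the linearization of the fluid system at $(1,1,1)$. It is hyperbolic, and its stable space is a line with nonzero $Z$ component (Appendix B). Let $P^s,P^u$ be its spectral projections.

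Given $\gamma>0$, there is a ball about $\xi_+$, of radius independent of small $s$, in which the field (7.2) differs from $J(\xi-\xi_+)$ by a map with Lipschitz constant at most $\gamma$. Let $\zeta$ be the difference of two orbits that stay in this ball for $\tau\ge0$. Variation of constants gives
$$\sup_{\tau\ge0}|\zeta|\lesssim|P^s\zeta(0)|,\qquad|P^u\zeta(0)|\lesssim\gamma\,|P^s\zeta(0)| .$$
For small $\gamma$, two such orbits with the same $Z(0)$ therefore coincide.

Comparison with the constant orbit $\xi_+$ shows that $Z<1$ along a profile. So any two profiles take a common value of $Z$ after entering the ball for good, and they agree up to translation. ∎

## Appendix A. Chapman–Enskog computations

In the variable $v/\sqrt T$, the operators $\mathsf L,\mathsf D$ at $\mu(\rho,0,T)$ are $\rho\sqrt T$ times those at $\mu_0=\mu(1,0,1)$. Also $\partial_T\mu^0_T=\frac12T^{-2}(|v|^2-5T)\mu_T^0$. This gives (2.5), with
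$$\kappa_0=\int\psi\,\mathsf L^{-1}(\psi\mu_0)\,dv,\qquad d_0=\int v_1\,\mathsf D^{-1}(v_1\mu_0)\,dv,\qquad\psi=\tfrac12v_1(|v|^2-5).$$

Appendix B needs the fact that heat diffuses faster than matter. The lower bound below is the first Chapman–Cowling approximation [CC]. The upper bound is a comparison with Maxwell molecules, in the spirit of [LMT].

**Lemma A.1.** *We have*
$$d_0\le\frac2{3\pi^{3/2}}<\frac{15}{64\sqrt\pi}\le\lambda_0 .$$

*Proof.* Let $\mathbb E$ denote expectation over independent standard Gaussians $v,v_*$ and a uniform $\sigma\in\mathbb S^2$. Put
$$n=v-v_*,\qquad\bar v=\tfrac12(v+v_*),\qquad n'=|n|\sigma,\qquad v'=\bar v+\tfrac12n',\qquad v_*'=\bar v-\tfrac12n' .$$
Hard spheres scatter isotropically at the rate $2\pi|n|$. We have $\mathbb E|n|=4/\sqrt\pi$ and $\mathbb E|n|^5=384/\sqrt\pi$.

Write $\chi=\chi_2$ at $T=1$. The Dirichlet form of $\mathsf D$ gives
$$d_0=\pi\,\mathbb E\,|n|\,(\chi(v')-\chi(v))^2 .$$
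On the other hand, $\mathbb E[v_1-v_1'\mid v]=v_1/2$, and the pair $(v,v')$ is exchangeable. Therefore
$$d_0=\mathbb E\,v_1\chi(v)=\mathbb E\,(v_1-v_1')(\chi(v)-\chi(v')).$$
The Cauchy–Schwarz inequality yields
$$d_0\le\frac1\pi\,\mathbb E\frac{(v_1-v_1')^2}{|n|}=\frac{\mathbb E|n|}{6\pi}=\frac2{3\pi^{3/2}} .$$

Next, $\psi(v')+\psi(v_*')-\psi(v)-\psi(v_*)=\frac12\bar v\cdot(n_1'n'-n_1n)$. Given $|n|$, its mean square is $|n|^4/18$. Hence
$$\int\psi\,\mathsf L(\psi\mu_0)\,dv=\frac\pi{36}\,\mathbb E|n|^5=\frac{32\sqrt\pi}3 .$$
Since $\mathbb E\psi^2=5/2$, the Cauchy–Schwarz inequality gives $\kappa_0\ge(5/2)^2\cdot3/(32\sqrt\pi)$, which is the bound on $\lambda_0$. The middle inequality is $128<45\pi$. ∎

## Appendix B. Construction and analysis of the fluid flames

With $\beta=c^{-2}$, system (1.3) is equivalent to
$$\lambda_0\dot\theta=\theta-Z,\qquad d_0\dot Y=Y-Z,\qquad\dot Z=\beta w(\theta)Y(1-Y). \tag{B.1}$$
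The function $w$ is smooth and positive.

**Proposition B.1.** *Let $w$ be monotone on $[0,1]$. There is $\beta_*=c_*^{-2}$, with*
$$\big(4d_0\max_{[0,1]}w\big)^{-1}\le\beta_*\le\big(4d_0w(0)\big)^{-1},$$
*such that there is no fluid flame for $\beta>\beta_*$ and exactly one, up to translation, for $\beta<\beta_*$. In the latter case, it is the only orbit that tends to $(1,1,1)$ with $Z<1$. It lies in $(0,1)^3$, tends to $0$ as $\tau\to-\infty$, and satisfies $Y<2Z$ at arbitrarily negative times.*

*Proof.* **1. The stable branch.** The linearization at $(1,1,1)$ has two positive eigenvalues and the negative eigenvalue $-m/d_0$, where $m>0$ solves $m(1+m)=\beta d_0w(1)$. On the stable eigenvector, $1-Z=(1+m)(1-Y)$. So exactly one orbit tends to $(1,1,1)$ with $Z<1$. A fluid flame must be this orbit, since it tends to $(1,1,1)$ by the integral formulas (7.4), now without error terms.

Use $Y$ as the independent variable on this orbit, and put $V=Y-Z$ and $\Lambda=d_0/\lambda_0$. By Lemma A.1, $\Lambda<1$. We have $V\sim m(1-Y)$ near $Y=1$, and
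$$\frac{dV}{dY}=1-\frac{\beta d_0w(\theta)Y(1-Y)}V,\qquad\theta=Y+(1-\Lambda)\int_Y^1\exp\Big(-\Lambda\int_Y^y\frac{dy'}{V(y')}\Big)dy. \tag{B.2}$$
The second formula gives the unique bounded solution of $d\theta/dY=\Lambda(\theta-Y+V)/V$. It shows that $Y<\theta<1$.

As $Y$ decreases, $V$ cannot reach zero at an interior point, since $dV/dY<0$ there when $V$ is small. Thus $V=V_\beta>0$ is defined on $(0,1)$, and $Z=Y-V$ is increasing.

If $V(0+)>0$, then $Z$ becomes negative and there is no flame. If $V(0+)=0$, then $0<V<Y$. In that case $Y=0$ is reached only as $\tau\to-\infty$, and $\theta\to0$ by (B.2). So a flame exists exactly when $V_\beta(0+)=0$. Let $\beta_*$ be the supremum of these $\beta$.

**2. Bounds.** Suppose that $4\beta d_0\max w\le1$. Then $dV/dY>1/2$ wherever $V=Y/2$. Hence $V<Y/2$ on $(0,1)$, and a flame exists with $Y<2Z$ throughout.

Conversely, on a flame the ratio $p=V/Y$ lies in $(0,1)$. With $t=-\log Y$, it satisfies
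$$\frac{dp}{dt}=p-1+\frac\alpha p,\qquad\alpha=\beta d_0w(\theta)(1-Y)\to\beta d_0w(0)\quad\text{as }t\to\infty. \tag{B.3}$$
The right side is at least $2\sqrt\alpha-1$. Since $p$ is bounded, $4\beta d_0w(0)\le1$. This proves the bounds on $\beta_*$, and it proves the whole proposition when $w$ is nonincreasing.

**3. Comparison.** Let $w$ be nondecreasing and $\beta<\tilde\beta$. We claim that $V_\beta<V_{\tilde\beta}$. This is true near $Y=1$, because $m$ increases with $\beta$.

At a largest point of equality, the second formula in (B.2) gives $\theta_\beta\le\theta_{\tilde\beta}$. This is where $\Lambda<1$ is used. The first formula then gives $d(V_{\tilde\beta}-V_\beta)/dY<0$, which is impossible. The claim follows, so flames exist for all $\beta<\beta_*$.

Finally, let $\beta<\tilde\beta<\beta_*$, and suppose that $p_\beta\ge1/2$ for all large $t$. For such $t$ we have $\alpha_\beta<1/4$, so $p+\alpha_\beta/p$ is increasing on $p\ge1/2$. Since $p_\beta<p_{\tilde\beta}<1$, equation (B.3) gives
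$$\frac d{dt}(p_{\tilde\beta}-p_\beta)\ge\alpha_{\tilde\beta}-\alpha_\beta\to(\tilde\beta-\beta)d_0w(0)>0 .$$
This contradicts boundedness. So $p_\beta<1/2$, that is, $Y<2Z$, for arbitrarily large $t$. ∎

To obtain the lower bound in Remark 1.2, multiply the first equation in (B.2) by $V$ and integrate along a flame. This gives
$$\beta d_0\int_0^1w(\theta)\,Y(1-Y)\,dY=\int_0^1V\,dY\le\tfrac12 .$$
For nondecreasing $w$ we have $w(\theta)\ge w(Y)$, and the bound follows on letting $\beta\uparrow\beta_*$.
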